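# NP ⊆ coNP/poly is consistent with probabilistic polynomial-time arithmetic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that Cook's theory PV₁ and Jeřábek's theory APC₁ cannot prove NP ⊄ coNP/poly, even when all true universal sentences are added as axioms. There is a model of these theories in which SAT has co-nondeterministic circuits of a fixed polynomial size at all sufficiently large lengths. By relativization, each theory $T^j_2$ is consistent with a collapse of the polynomial hierarchy. If one-way functions exist, APC₁ is consistent with NP = coNP. We also extend the unprovability theorem of Pich and Santhanam to APC₁ and $S^1_2$.

## 1. Introduction

Can feasible reasoning prove the main conjectures of complexity theory? See [Oli] and [KPS] for surveys of this question. For NP versus coNP, the best previous results are as follows.

* Krajíček and Pudlák [KP] showed that PV₁ does not prove superpolynomial Extended Frege lower bounds. In their formalization the size bound need not be a length, and no polynomial upper bound is obtained in the model.
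* Pich and Santhanam [PS], building on Krajíček [Kra11], showed that PV₁ cannot prove that an NP language is hard *on average* for co-nondeterministic circuits of *subexponential* size at *all* large lengths. They left the case of APC₁ open.
* Li and Oliveira [LO] obtained a result of this type for APC₁, but at the third level of the hierarchy. Ježil and Tsintsilidas [JT] extended [PS] to the fragment $\mathrm{PV}_1+\mathrm{LLIND}(s\Sigma^b_1)$ of $S^1_2$.
* Chen, Li and Oliveira [CLO] treated worst-case polynomial lower bounds at all large lengths, but only for *intuitionistic* $S^1_2$.
* Under strong derandomization assumptions, Chen, Rothblum and Tell [CRT] showed that APC₁ does not prove NP ≠ PSPACE.

The unconditional question for NP ⊄ coNP/poly in classical PV₁ remained open. We settle it, for a stronger theory.

### The theory

Let $\mathcal L$ be the language of PV₁, with symbols for all polynomial-time functions, and let $\mathbb N$ be its standard model. We identify numbers with strings. Log denotes the set of lengths. Polynomials have nonnegative integer coefficients and positive constant term.

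A *probabilistic axiom* is a sentence $\forall a\,\exists r\,\forall \vec v\;\theta(a,r,\vec v)$, with $\theta$ quantifier-free, for which some polynomial $p$ satisfies
$$\Pr_{r\in\{0,1\}^{p(|a|)}}\big[\mathbb N\models\forall\vec v\,\theta(a,r,\vec v)\big]\ \ge\ 1/p(|a|)\qquad\text{for every }a .$$
We call such an $r$ *good* for $a$. Let **PM**, for "probabilistic method", be the set of all probabilistic axioms.

PM is true in $\mathbb N$. It implies every true universal sentence, and hence PV₁. It also implies the dual weak pigeonhole principle dWPHP(PV), which says that a polynomial-time map from $[a|b|]$ to $[a(|b|+1)]$ is not onto. Indeed, a sufficiently long random $r$, reduced modulo $a(|b|+1)$, avoids the range with probability at least $1/(2|b|+2)$. So PM contains APC₁ = PV₁ + dWPHP(PV) [Jer].

### Results

Let $V(x,y)$ say that $|y|=|x|$ and that $y$ begins with a satisfying assignment of the circuit encoded by $x$. The encoding allows padding. Put $\mathrm{Sat}(x):=\exists y\,V(x,y)$. Circuit size counts inputs, gates and wires.

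Let $\mathrm{Corr}_c(n,D)$ say that $D$ is a circuit of size at most $n^c$ and
$$\forall x\in\{0,1\}^n\ \big(\neg\mathrm{Sat}(x)\leftrightarrow\exists z\;D(x,z)=1\big).$$
Define
$$\mathrm{UB}_c:\qquad \exists n_0\in\mathrm{Log}\ \ \forall n\in\mathrm{Log}\ \big(n\ge n_0\to\exists D\ \mathrm{Corr}_c(n,D)\big).$$
The conjecture NP ⊄ coNP/poly asserts $\neg\mathrm{UB}_c$ for every $c$.

**Theorem 1.**
(a) There is a constant $c$ such that $\mathrm{PM}+\mathrm{UB}_c$ is consistent.
(b) If NP ⊄ coNP/poly, then every rational $c>1$ has this property.

The lower bound shown unprovable here is worst-case, has fixed polynomial size, and is only required to hold infinitely often.

**Corollary 2.** For every $j\ge0$ there are a model of $T^j_2$ (of PM, if $j=0$) and a length $n_0$ in it with the following property. Every bounded formula $\varphi(x)$ agrees with some parameter-free $\Sigma^b_{j+3}$ formula on all $x$ with $|x|\ge n_0$.

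In this sense, no finite fragment of Buss's $S_2$ proves that the polynomial hierarchy is infinite.

**Theorem 3.** If one-way functions exist, there is a polynomial-time predicate $P(e,x,z)$, with $|z|$ polynomially bounded in $|e|+|x|$, such that PM is consistent with
$$\exists e\,\forall x\,\big(\neg\mathrm{Sat}(x)\leftrightarrow\exists z\,P(e,x,z)\big).$$

Hardwiring $e$ gives a single machine witnessing NP = coNP in the model. Theorem 3 is incomparable with [CRT]. It uses only the basic assumption of cryptography, but its machine may have a nonstandard code, whereas their verifier is standard.

The results of [PS, JT] use a formalization in which $2^n$ is a length. Fix a polynomial-time verifier for a language $L\in\mathrm{NP}$, a rational $\delta\in(0,1)$, and a standard $n_0\ge2$.

* $\mathrm{LB}^{\rm wst}$ says: whenever $n\ge n_0$ and $2^n\in\mathrm{Log}$, every nondeterministic circuit of size at most $2^{n^\delta}$ differs from the complement of $L$ on some $n$-bit input.
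* $\mathrm{LB}^{\rm avg}$, the sentence of [PS], demands at least $(1/2-2^{-n^\delta})2^n$ such inputs.

**Theorem 4.**
(a) $\mathrm{PM}\nvdash\mathrm{LB}^{\rm wst}$.
(b) $S^1_2+\mathrm{dWPHP(PV)}\nvdash\mathrm{LB}^{\rm avg}$.

**Scope.** In Theorem 1 the exponent is standard, while the threshold $n_0$ may be nonstandard. PV₁ decides all closed bounded sentences, so a version with a standard threshold is consistent only if it is true. We do not prove Theorem 1 for $S^1_2$. We make no claim about NP ⊄ P/poly or about propositional proof lengths.

### Method

Antonelli, Dal Lago, Davoli, Oitavem and Pistone [ADDOP] add an uninterpreted symbol to bounded arithmetic and extract polynomial-time oracle algorithms from proofs. They then interpret the symbol at random and sample it lazily. We apply this idea to Skolem functions, both those of PM and those of the upper bound.

A refutation of $\mathrm{UB}_c$ yields an algorithm that makes a constant number of requests of the form "give me a satisfying assignment or an unsatisfiability certificate for $x$". It ends holding both for some $x$. We give it random circuits under which *every* $x$ has a certificate, namely a signature on $x$.

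We cannot tell which requests are satisfiable, and an assignment for a long formula may contain signatures on shorter ones. A finite-injury argument deals with both problems. It makes the algorithm produce a signature on some $x$ from a few assignments not much longer than $x$, without requesting that signature. Unless NP ⊆ coNP/poly, our signatures carry too much entropy for this.

The finite-injury argument is modelled on Ackermann's substitution method (see [Avi]). The signatures combine Lamport's scheme [Lam], polynomial designs [NW], and the cryptographic device of binding and hiding modes. The idea of deriving exponentially small success probabilities from NP ⊄ coNP/poly is due to Drucker [Dru].

## 2. From refutations to oracle algorithms

In this section $V$ may be any NP verifier. Add to $\mathcal L$ a constant $e$ and unary function symbols $K$ and $W$. Let Adm, Dom and $Q$ be quantifier-free $\mathcal L$-formulas, and write
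$$\mathrm{Cert}(x,z):=Q(e,K(1^{|x|}),x,z).$$
Let $\Gamma$ consist of three sentences:

* (Γ1) $\forall u\ \mathrm{Adm}(e,u,K(u))$.
* (Γ2) $\forall x\ \big(\mathrm{Dom}(e,x)\to V(x,W(x))\vee\mathrm{Cert}(x,W(x))\big)$.
* (Γ3) $\forall x,y,z\ \neg\big(\mathrm{Dom}(e,x)\wedge V(x,y)\wedge\mathrm{Cert}(x,z)\big)$.

A triple $(x,y,z)$ violating (Γ3) is a *conflict*.

**Lemma 5.** Suppose $\mathrm{PM}+\Gamma$ is inconsistent. Then there are a probabilistic axiom with polynomial $p$, a constant $k\geq 1$, and a deterministic oracle algorithm $A^{F,K,W}(e)$ such that:

1. $A$ makes at most $k$ queries. At each moment, its running time is polynomial in $|e|$ and the lengths of the answers received so far.
2. $A$ either fails or outputs a conflict $(x,y,z)$. In the latter case it has queried $W(x)$.
3. If $e,K,W$ satisfy (Γ1) and (Γ2) over $\mathbb N$, and each answer $F(a)$ received is good for $a$, then $A$ does not fail.

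*Proof.* By compactness, finitely many probabilistic axioms suffice for the inconsistency. They follow from a single probabilistic axiom, obtained by conjoining their matrices and using disjoint blocks of $r$. If the original polynomials are $p_l$, then $p=\sum p_l+\prod p_l$ works.

Skolemize this axiom as $\forall a,\vec v\ \theta(a,F(a),\vec v)$. Together with $\Gamma$ it forms an inconsistent universal theory. By Herbrand's theorem, some finite set of closed instances of that theory has no model.

The algorithm evaluates these instances in $\mathbb N$, expanded by its input and oracles. If an instance of (Γ3) is false, it queries $W$ at the corresponding $x$ and outputs the conflict. Otherwise it fails. The terms evaluated are fixed, which gives (1). Under the hypotheses of (3), all instances of the other sentences are true, so some instance of (Γ3) is false. ∎

From now on the values $F(a)\in\{0,1\}^{p(|a|)}$ are uniformly random, and $F$ is independent of all other data.

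**Lemma 6.** Suppose a deterministic procedure makes at most $B$ queries to $F$, each of length at most $N$. If the values of $F$ on strings of length at most $N$ are $B$-wise independent, then all answers are good with probability at least $p(N)^{-B}$.

*Proof.* Sample $F$ lazily. Conditional on the previous answers, the answer to a new query is uniform. It is therefore good with probability at least $1/p(N)$. ∎

For constant $B$, such an $F$ has a seed of length $\mathrm{poly}(N)$ and can be evaluated in time $\mathrm{poly}(N)$. Take a random polynomial of degree less than $B$ over a large enough binary field, and truncate its values.

## 3. Rewinding

In this section $V$ is the SAT verifier. Fix $m\ge2$. The *rank* of a string $x$ is the least $i\ge1$ with $|x|<m^i$.

A *setup* is a triple $(e,K,S)$ such that (Γ1) holds and $\mathrm{Cert}(x,S(x))$ holds for every $x$ satisfying $\mathrm{Dom}(e,x)$. Thus $S$ certifies satisfiable and unsatisfiable $x$ alike. The setup is *$(m,d)$-bounded* if $|e|\le m^d$ and $|K(u)|,|S(u)|\le(m+|u|)^d$ for all $u$.

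A *table* is a finite partial function $\tau$ such that $V(x,\tau(x))$ holds throughout its domain. Define
$$W_\tau(x)=\begin{cases}\tau(x)&\text{if }x\in\operatorname{dom}\tau,\\ S(x)&\text{otherwise.}\end{cases}$$
For every table $\tau$, the function $W_\tau$ satisfies (Γ2).

**Lemma 7.** Suppose $\mathrm{PM}+\Gamma$ is inconsistent, and fix $d\ge1$. There are constants $R,B,\kappa$ and deterministic procedures $G_0,\dots,G_R$ with the following properties for every $m\ge2$ and every $(m,d)$-bounded setup. The procedures receive $m$, $e$ and a table, and have oracles $F,K,S$. Let $\mathcal T_i$ be the set of tables with at most $B$ entries, all of rank at most $i$.

1. For $\tau\in\mathcal T_i$, the procedure $G_i(\tau)$ runs in time $m^{O(1)}$ and makes at most $B$ queries, all of length less than $m^R$. It never queries $S$ on $\operatorname{dom}\tau$.
2. For $B$-wise independent $F$, the procedure $G_0(\emptyset)$ outputs a conflict with probability at least $m^{-\kappa}$.
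3. Suppose $G_0(\emptyset)$ outputs a conflict $(x,y,z)$, and let $i$ be the rank of $x$. Then $i\le R$, and there is $\tau\in\mathcal T_i$ with $x\in\operatorname{dom}\tau$ such that $G_i(\tau)$, with the same oracles, outputs $(x,y,z)$.

Moreover, $|\mathcal T_i|\le2^{2Bm^i}$.

*Proof.* Take $A$ and $k$ from Lemma 5. The answers of $F$, $K$ and $W_\tau$ are polynomially bounded, uniformly in $\tau$, and $A$ makes at most $k$ queries. So there is a constant $R$, depending only on $A$, $p$ and $d$, such that all its queries have length less than $m^R$.

Let $G_R(\tau)$ run $A^{F,K,W_\tau}(e)$ and return the result. For $i=R,\dots,1$, define $G_{i-1}(\tau)$ as follows.

> Set $\sigma:=\tau$ and repeatedly call $G_i(\sigma)$. If the call returns a conflict $(x,y,z)$ where $x$ has rank $i$ and $x\notin\operatorname{dom}\sigma$, add $x\mapsto y$ to $\sigma$ and repeat. Otherwise return the result of the call.

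Tables are local variables. In particular, adding an entry of rank $i$ discards all entries of higher rank found during the preceding call.

*The number of runs is bounded.* Put $r_R=1$ and $r_{i-1}=r_i2^{kr_i}$. We show by downward induction that $G_i$, on any table, runs $A$ at most $r_i$ times.

Assume this for $G_i$. During one call $G_i(\sigma)$, list in order all queries of rank $i$ that the runs of $A$ make to $W$, including repetitions. There are at most $kr_i$ of them. Write 1 for a query in $\operatorname{dom}\sigma$ and 0 otherwise. Pad with zeros to obtain $\chi(\sigma)\in\{0,1\}^{kr_i}$.

Suppose $G_{i-1}$ now passes from $\sigma$ to $\sigma'=\sigma\cup\{x\mapsto y\}$. By Lemma 5(2), $x$ occurs in the list. The executions of $G_i(\sigma)$ and $G_i(\sigma')$ agree until the first query $W(x)$. This is because their tables differ only at $x$, and the inner loops test membership in a table only for strings of rank greater than $i$.

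At this query the bit changes from 0 to 1, and all earlier bits are unchanged. Hence $\chi(\sigma')>\chi(\sigma)$ lexicographically. So $G_{i-1}$ makes at most $2^{kr_i}$ calls, which completes the induction.

*Property 1.* Set $B=kr_0$. The bounds on time and queries follow from the bound on runs. Every table used inside $G_i(\tau)$ extends $\tau$, so $S$ is never queried on $\operatorname{dom}\tau$.

*Property 2.* By Lemma 6, all answers of $F$ during $G_0(\emptyset)$ are good with probability at least $p(m^R)^{-B}$. This is at least $m^{-\kappa}$ for a suitable constant $\kappa$. On this event no run of $A$ fails.

*Property 3.* The string $x$ was queried, so $i\le R$. Each procedure returns the result of its last call. Hence the final conflict was returned by some call $G_i(\sigma)$ and then passed on by the calling $G_{i-1}$. Since $x$ has rank $i$, this requires $x\in\operatorname{dom}\sigma$.

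The entries of $\sigma$ were added by $G_0,\dots,G_{i-1}$, so they have rank at most $i$. They came from distinct runs of $A$, so there are at most $B$ of them. Take $\tau=\sigma$.

Finally, there are fewer than $2^{2m^i}$ pairs of strings of length less than $m^i$. This gives the bound on $|\mathcal T_i|$. ∎

## 4. Signatures from worst-case hardness

Let $V$ be any NP verifier, with language $L$. For $\phi\in L$, let $w(\phi)$ be its lexicographically first witness. Fix parameters $m,R,\ell$, with $m$ large, and a prime $q$ with
$$m\log m\le q\le2m\log m .$$

**Index sets.** Let $x$ have rank $i\le R$. Pad it to $x10\cdots0\in\{0,1\}^{m^i}$. Read this string as the coefficient vector of a polynomial $f_x$ over $\mathbb F_q$ in $i$ variables, with individual degrees less than $m$. Put
$$I_i=\mathbb F_q^{\,i}\times\mathbb F_q,\qquad J_x=\{(\alpha,f_x(\alpha)):\alpha\in\mathbb F_q^{\,i}\},\qquad I=I_1\sqcup\dots\sqcup I_R .$$
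Then $|J_x|=q^i$. Strings of different ranks have disjoint index sets. By the Schwartz–Zippel lemma, for $x'\ne x$,
$$|J_x\cap J_{x'}|\le (im/q)\,q^i.\tag{1}$$

**Keys.** A *key* is an array $(\phi_{j,0},\phi_{j,1})_{j\in I}$ of $\ell$-bit strings. An *opening* of $x$ is a list $(\beta_j,y_j)_{j\in J_x}$, with $\beta_j\in\{0,1\}$, such that $V(\phi_{j,\beta_j},y_j)$ holds for all $j\in J_x$. Its *pattern* is $(\beta_j)_{j\in J_x}$.

Let $\mu_0$ be a distribution on $\{0,1\}^\ell\setminus L$, and let $\mu_1$ be a distribution on $\{0,1\}^\ell\cap L$. For each $j\in I$, independently choose a uniform bit $b_j$, a string $v_j\sim\mu_1$, and a *decoy* $u_j$. Set
$$\phi_{j,b_j}=v_j,\qquad\phi_{j,1-b_j}=u_j,\qquad S(x)=\big(b_j,\,w(\phi_{j,b_j})\big)_{j\in J_x}.$$
Whatever the decoys are, $S(x)$ is an opening of $x$. We consider two experiments.

* In the **binding** experiment, $u_j\sim\mu_0$. Then every opening of $x$ has pattern $b|_{J_x}$.
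* In the **hiding** experiment, $u_j\sim\mu_1$. Then the key is independent of $b$.

A procedure *predicts at rank $i$* if it outputs a triple $(x,y,z)$ such that $x$ has rank $i$, it has not queried $S(x)$, and $z$ is an opening of $x$ with pattern $b|_{J_x}$.

**Lemma 8.** Suppose $q\ge2Bim$. Consider a procedure that has access to the key and to independent randomness, and that makes at most $B$ queries to $S$. In the hiding experiment, it predicts at rank $i$ with probability at most $2^{-q^i/2}$.

*Proof.* Condition on the key and the randomness. The vector $b$ is still uniform. The procedure is now a decision tree in which a query $S(x')$ reads $b|_{J_{x'}}$. At each leaf the output is fixed and the unread bits are uniform. If the output $x$ has rank $i$ and was not queried, then by (1) at least $q^i(1-Bim/q)\ge q^i/2$ positions of $J_x$ are unread. ∎

**Lemma 9.** Let $E$ be an event determined by $(b_j,v_j,u_j)_{j\in I}$ and an independent random seed. Suppose that:

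* after fixing everything except any one decoy, $E$ is computed by a nondeterministic circuit of size $s$;
* for all $\mu_0,\mu_1$, we have $\Pr_{\rm binding}[E]-\Pr_{\rm hiding}[E]\ge\gamma>0$.

Then $\{0,1\}^\ell\setminus L$ has a nondeterministic circuit of size $\mathrm{poly}(s,\ell,|I|,1/\gamma)$.

*Proof.* We may assume that $L$ and its complement both contain $\ell$-bit strings. Put $\varepsilon=\gamma/|I|$.

Given $\mu_0,\mu_1$, change the decoys from $\mu_0$ to $\mu_1$ one at a time. Some step decreases $\Pr[E]$ by at least $\varepsilon$. By averaging, we can fix all other variables and retain this gap. This gives a nondeterministic circuit $C$ of size $s$ with
$$\mathbb E_{u\sim\mu_0}C(u)-\mathbb E_{v\sim\mu_1}C(v)\ge\varepsilon .$$

Consider the finite zero-sum game in which one player picks $\ell$-bit strings $u\notin L$ and $v\in L$, and the other picks a nondeterministic circuit $C$ of size $s$. The payoff is $C(u)-C(v)$. Its expectation depends only on the marginals of $(u,v)$. By the minimax theorem, some distribution on circuits satisfies $\mathbb E_C[C(u)-C(v)]\ge\varepsilon$ for all such $u,v$.

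Hence there is a number $t$ with $\mathbb E_C\,C(u)\ge t+\varepsilon/2$ for all $u\notin L$, and $\mathbb E_C\,C(v)\le t-\varepsilon/2$ for all $v\in L$. By Hoeffding's inequality and a union bound, some list of $O(\ell/\varepsilon^2)$ circuits approximates all $2^\ell$ expectations with error less than $\varepsilon/2$.

Accept if at least a $t$ fraction of the listed circuits accept. This is a nondeterministic computation: guess a witness for each circuit and count the valid ones. ∎

## 5. Proof of Theorem 1

Take $V$ to be the SAT verifier and $\ell=m$.

**Lemma 10.** There is an absolute constant $h$ with the following property. For each fixed $R$, all large $m$, every key, and $1\le n<m^R$, the relation "$z$ is an opening of $x$" on $n$-bit strings $x$ has a circuit $D_n$ of size at most $nm^h$. This circuit can be constructed from the key in time $m^{O(1)}$.

*Proof.* Let $i$ be the rank of $n$-bit strings. For large $m$ we have $i\le m$ and $q^i\le m^{i+1}\le nm^2$.

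Evaluate $f_x$ on all of $\mathbb F_q^{\,i}$, one variable at a time. Each of the $i$ stages computes at most $q^i$ linear combinations of $m$ field elements.

The input $z$ has one slot $(\beta,y)$ for each $\alpha\in\mathbb F_q^{\,i}$. Use $f_x(\alpha)$ and $\beta$ to select one of $2q$ hardwired strings $\phi$, and check $V(\phi,y)$. The total cost per point $\alpha$ is bounded by a polynomial in $m$ that does not depend on $R$. ∎

Fix a rational $c>1$ and suppose that $\mathrm{PM}+\mathrm{UB}_c$ is inconsistent. We show that NP ⊆ coNP/poly. This proves (b). It also proves (a), because if NP ⊆ coNP/poly then $\mathbb N$ itself satisfies $\mathrm{PM}+\mathrm{UB}_{c'}$ for some $c'$.

**The theory Γ.** Define the three formulas as follows.

* $\mathrm{Dom}(e,x)$ says $|x|\ge|e|$.
* $Q(e,D,x,z)$ says $D(x,z)=1$.
* $\mathrm{Adm}(e,u,D)$ says that if $|u|\ge|e|$, then $D$ is a nondeterministic circuit with $|u|$ ordinary inputs and size at most $|u|^c$.

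Over PV₁, $\Gamma$ implies $\mathrm{UB}_c$ with $n_0=|e|$. So $\mathrm{PM}+\Gamma$ is inconsistent.

**Constants.** Put $g=\lceil h/(c-1)\rceil$. Choose $d\ge g$ so that circuits of size at most $n^c$ have descriptions and inputs of length at most $(2+n)^d$. Then take $R,B,\kappa$ and the procedures $G_i$ from Lemma 7. Let $m$ be any sufficiently large integer, and let $\mu_0,\mu_1$ be arbitrary.

**The setup.** Sample a key as in Section 4 and put $e=1^{m^g}$. For a string $u$ of length $n$, define $K(u)$ and $S(u)$ as follows.

* If $m^g\le n<m^R$, let $K(u)=D_n$, and let $S(u)$ be the opening from Section 4. The size of $D_n$ is at most $nm^h\le n^c$.
* If $n\ge\max(m^g,m^R)$, let $K(u)$ be a trivial circuit accepting everything, and let $S(u)$ be empty.
* If $n<m^g$, let both be empty.

For every choice of decoys, this is an $(m,d)$-bounded setup. Let $F$ be $B$-wise independent on strings of length at most $m^R$, with a seed of length $m^{O(1)}$.

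**The event.** Let $E$ be the event
$$\text{there are }i\in\{1,\dots,R\}\text{ and }\tau\in\mathcal T_i\text{ such that }G_i(\tau)\text{ predicts at rank }i .$$

*In the binding experiment*, Lemma 7(2) shows that $G_0(\emptyset)$ outputs a conflict $(x,y,z)$ with probability at least $m^{-\kappa}$. In that case $m^g\le|x|<m^R$, so $z$ is an opening of $x$, and its pattern must be $b|_{J_x}$. By Lemma 7(3) and 7(1), some $G_i(\tau)$ outputs this triple without querying $S(x)$, where $i$ is the rank of $x$ and $\tau\in\mathcal T_i$. Hence
$$\Pr_{\rm binding}[E]\ge m^{-\kappa}.$$

*In the hiding experiment*, Lemma 8 applies to each fixed $G_i(\tau)$, because $K$ depends only on the key and $F$ is independent. Since $q\ge m\log m$, a union bound gives
$$\Pr_{\rm hiding}[E]\ \le\ \sum_{i=1}^R2^{\,2Bm^i-q^i/2}\ \le\ 2^{-m}.$$

*The event has small nondeterministic circuits.* Fix everything except one decoy. Hardwire the fixed data and the witnesses $w(v_j)$. The circuit guesses $i$ and $\tau$, checks that $\tau\in\mathcal T_i$, simulates $G_i(\tau)$, and checks the prediction. It computes $F$ from the seed, $K$ from the key, and $S$ from the hardwired bits and witnesses. Its size is $m^{O(1)}$, independently of $\mu_0,\mu_1$.

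Now apply Lemma 9 with $\gamma=m^{-\kappa}/2$ and $|I|=m^{O(1)}$. For all large $m$, the unsatisfiable instances of length $m$ have nondeterministic circuits of size $m^{O(1)}$. Thus NP ⊆ coNP/poly. ∎

## 6. Proof of Corollary 2

We use the following facts about the theories $\mathrm{PV}_{j+1}$ [KPT; Kra95, §5.3]. The theory $\mathrm{PV}_{j+1}$ is true and universal, and it contains $T_2^j$ for $j\ge1$. Its symbols denote exactly the functions in $\mathrm{FP}^{\Sigma^p_j}$. Its quantifier-free formulas are provably $\Delta^b_{j+1}$.

Define $\mathrm{PM}_j$ like PM, in this language. Give all circuits, including those in the definition of $V$, gates for a fixed $\Sigma^p_j$-complete set. Sections 2–5 use the symbols of the language only by evaluating them and by turning polynomial-time computations into circuits. They therefore apply verbatim with this oracle. So $\mathrm{PM}_j$ is consistent with the relativized $\mathrm{UB}_c$, for some $c$. We now follow Yap's argument [Yap].

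**Claim.** For every bounded formula $\varphi(\vec x)$ there are polynomials $p_1,\dots,p_t$ with $p_l(n)\ge n$, and a formula $\varphi^*(\vec x,1^n,\vec D)$ consisting of bounded existential quantifiers followed by a quantifier-free matrix, such that
$$\mathrm{PM}_j\vdash\ |\vec x|\le n\wedge\bigwedge_l\mathrm{Corr}_c(p_l(n),D_l)\ \to\ (\varphi\leftrightarrow\varphi^*).$$

We use induction on $\varphi$, written with $\wedge$, $\neg$ and bounded $\exists$. Atomic formulas and conjunctions are immediate. For a bounded existential quantifier, replace $n$ by a polynomial in $n$ that also bounds the length of the new variable.

For negation, apply the Cook–Levin reduction to $\varphi^*$ and pad the resulting instance $\xi$ to a polynomial length $p_{t+1}(n)$. Witnesses translate in both directions by functions of the language. The correctness of these translations is a true universal sentence, so it is provable in $\mathrm{PM}_j$. Given $\mathrm{Corr}_c(p_{t+1}(n),D_{t+1})$, it follows that $\neg\varphi^*$ is equivalent to $\exists z\,D_{t+1}(\xi,z)=1$. This proves the claim.

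In a model of $\mathrm{PM}_j+\mathrm{UB}_c$, for all $x$ with $|x|\ge n_0$, we obtain
$$\varphi(x)\ \leftrightarrow\ \exists\vec D\,\Big(\bigwedge_l\mathrm{Corr}_c(p_l(|x|),D_l)\wedge\varphi^*(x,1^{|x|},\vec D)\Big).$$
The formula $\mathrm{Corr}_c$ is $\Pi^b_{j+2}$, and the circuits are polynomially bounded. So the right side is $\Sigma^b_{j+3}$. ∎

## 7. Proof of Theorem 3

If one-way functions exist, then there is a signature scheme for messages of arbitrary length with the following properties [Rom]. Verification is deterministic and polynomial-time, and honest signatures always verify. A probabilistic polynomial-time algorithm with a signing oracle produces a valid signature on a new message only with negligible probability.

Following the idea of incompressible signatures [GWZ], we sign each formula together with a long random string.

Let $e=(1^m,vk)$, where $vk$ is a verification key for security parameter $m$. Let $P(e,x,z)$ say that $z=(s,\pi)$, where $|s|=m^2(|x|+1)$ and $\pi$ is a valid signature on $\langle x,s\rangle$ within the scheme's polynomial length bound.

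In $\Gamma$, let Adm and Dom be identically true, and let Cert be $P$. The symbol $K$ is unused. Then $\Gamma$ implies the sentence in Theorem 3. Suppose that $\mathrm{PM}+\Gamma$ is inconsistent.

Generate the keys honestly. For each $x$, choose an independent uniform string $s_x$ of the required length and an honest signature $\pi_x$ on $\langle x,s_x\rangle$. Put $S(x)=(s_x,\pi_x)$. For every outcome this is an $(m,d)$-bounded setup, where $d$ is a constant. Apply Lemma 7.

With probability at least $m^{-\kappa}$, the procedure $G_0(\emptyset)$ outputs a conflict $(x,y,(s,\pi))$. By sampling $F$ and $S$ lazily, it can be run in probabilistic polynomial time with a signing oracle. So by unforgeability, it outputs a conflict with $s\ne s_x$ only with negligible probability.

By Lemma 7(3), the following event therefore has probability at least $m^{-\kappa}/2$ for large $m$:

> For some $i\le R$, some $\tau\in\mathcal T_i$ and some $x\in\operatorname{dom}\tau$ of rank $i$, the certificate output by $G_i(\tau)$ has first component $s_x$.

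Now fix such $i$, $\tau$ and $x$. The procedure $G_i(\tau)$ never queries $S(x)$, so its output is independent of $s_x$. Also $|s_x|\ge m^{i+1}$. Hence the event has probability at most
$$\sum_{i=1}^R B\,2^{\,2Bm^i-m^{i+1}},$$
which is negligible. This is a contradiction. ∎

## 8. Proof of Theorem 4

Now $V$ is the given verifier for $L$. Both theories are true in $\mathbb N$, so any lower bound that they prove is true.

### Part (a)

Suppose $\mathrm{PM}\vdash\mathrm{LB}^{\rm wst}$. Let Adm say that $e=(1^{2^n},D)$, where $n\ge n_0$ and $D$ is a nondeterministic circuit with $n$ ordinary inputs and size at most $2^{n^\delta}$. Let Dom say $|x|=n$, and let Cert say $D(x,z)=1$. The symbol $K$ is unused. Then $\mathrm{PM}+\Gamma$ is inconsistent. Take $A$ and $k$ from Lemma 5.

For large $n$, use Section 4 with $m=n+1$, $R=1$ and $\ell=n^{\lceil2/\delta\rceil}$. Let $D$ check openings. Its size is polynomial in $n$, so it is admissible.

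Let $\tau$ be the table $x\mapsto w(x)$ on all of $L\cap\{0,1\}^n$. Run $A$ with $W_\tau$ and a $k$-wise independent $F$, answering $W$-queries of other lengths by the empty string. Let $E$ be the event that this procedure predicts at rank 1.

By Lemmas 5 and 6, the procedure outputs a conflict $(x,y,z)$ with probability at least $2^{-O(n)}$. Such an $x$ lies in $\operatorname{dom}\tau$, so $S(x)$ was not queried. Thus $\Pr_{\rm binding}[E]\ge2^{-O(n)}$. By Lemma 8, $\Pr_{\rm hiding}[E]\le2^{-q/2}=2^{-\omega(n)}$.

With $\tau$ and the witnesses $w(v_j)$ hardwired, $E$ has circuits of size $2^{O(n)}$. By Lemma 9, the complement of $L$ at length $\ell$ has a nondeterministic circuit of size $2^{O(n)}<2^{\ell^\delta}$. This contradicts the truth of $\mathrm{LB}^{\rm wst}$. ∎

### Part (b)

We use Wilkie's witnessing theorem [Kra95, §7.3]. It states that if $S^1_2+\mathrm{dWPHP(PV)}$ proves $\forall a\,\exists b\,\psi(a,b)$, with $\psi$ a quantifier-free $\mathcal L$-formula, then a probabilistic polynomial-time algorithm finds such a $b$ for each $a$ with probability at least $2/3$. As in [Kra11, PS], we also use Nisan–Wigderson reconstruction.

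Suppose the theory proves $\mathrm{LB}^{\rm avg}$. It then proves $\mathrm{LB}^{\rm wst}$, and hence the following statement:

> Let $(1^{2^n},D)$ be admissible, and let $(W_x)_{x\in\{0,1\}^n}$ be a list such that every $x$ satisfies $V(x,W_x)$ or $D(x,W_x)=1$. Then a conflict exists.

The hypothesis can be checked in time polynomial in the input length. So a probabilistic algorithm $A'$ finds a conflict in time polynomial in its input length, with probability at least $2/3$.

For large $n$, choose a prime $\ell\in[n^{2/\delta},2n^{2/\delta}]$ and put $\varepsilon=2^{-\ell^\delta}\le2^{-n^2}$. Applying $\mathrm{LB}^{\rm avg}$ to the two constant circuits shows that the density of $L$ in $\{0,1\}^\ell$ is within $\varepsilon$ of $1/2$.

For $x\in\{0,1\}^n$, let $H_x\subseteq\mathbb F_\ell^2$ be the graph of the univariate polynomial with coefficient vector $x$. These sets have size $\ell$, and any two meet in fewer than $n$ points. Choose independent uniform strings $\omega_1,\dots,\omega_{3n}\in\{0,1\}^{\mathbb F_\ell^2}$, and define the polynomial-size circuit
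$$D(x,(t,y))=V(\omega_t|_{H_x},\,y).$$
With probability at least $1-2^n(2/3)^{3n}\ge1/2$, every $x$ has a certificate.

For $x\in L$, put $W_x=w(x)$. For $x\notin L$, let $W_x$ be the first certificate of $x$, or the empty string if there is none. On these inputs $A'$ runs in time $2^{O(n)}$ and finds a conflict with probability at least $1/3$. So for some fixed $x^*\in L$ and $t^*$, it finds a witness for $\xi=\omega_{t^*}|_{H_{x^*}}$ with probability at least $2^{-n}/(9n)$.

By averaging, fix the coins of $A'$ and all seed bits other than $\xi$ so as to retain this probability. Each $W_x$ now depends on fewer than $n$ bits of $\xi$, and $W_{x^*}$ depends on none. The whole list can therefore be computed by lookup tables of total size $2^{O(n)}$.

We obtain a deterministic circuit of size $2^{O(n)}$ that accepts $\xi$ exactly when it finds a witness for $\xi$. It disagrees with $L$ on a fraction of inputs at most
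$$\tfrac12+\varepsilon-\frac{2^{-n}}{9n}\ <\ \tfrac12-\varepsilon .$$
Its negation contradicts $\mathrm{LB}^{\rm avg}$ at length $\ell$. ∎
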